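\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\dd{\mathcal{D}}\def\ii{\mathcal{I}}\def\kk{\mathcal{K}}
\def\d{\,\mathrm{d}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\scal}[1]{\langle #1\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}
\title[The spectrum of the Poincar\'e--Sobolev operator]{Closed trajectories and the spectrum of the Poincar\'e--Sobolev operator in convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a smooth planar domain with positively curved boundary, and let $A=\Delta^{-1}\partial_2^2$ be the operator that governs internal waves in $\Omega$. We determine $A$ up to unitary equivalence in terms of the closed trajectories of a billiard map. Frequencies with irrational rotation number carry no spectral mass, the absolutely continuous part has infinite multiplicity on the other frequencies, and the singular part is an explicit sum of multiplication operators. In particular, there is no singular continuous spectrum if the boundary is analytic, and the spectrum is purely absolutely continuous for a generic smooth boundary. The proof treats generalized eigenfunctions as distributions on the boundary whose Fourier transform vanishes on two lines.
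\end{abstract}

\subjclass{35P05; 37E10; 76B55}
\keywords{Sobolev's problem; internal waves; singular spectrum; rotation number; Heisenberg uniqueness pairs}
\maketitle

\section{Introduction}

Our purpose is to solve the spectral problem of Poincar\'e and Sobolev for smooth, positively curved planar domains. We reduce it to a uniqueness question for the Fourier transform on the boundary, which we then answer with the help of a dynamical system.

Throughout, $\Omega\subset\R^2$ is a bounded convex domain whose boundary $\Gamma$ is $C^\infty$ and has positive curvature. Small oscillations of a rotating or stratified fluid in $\Omega$ obey
\begin{equation}\label{eq:sob}
\partial_t^2\Delta u+\partial_2^2u=0,\qquad u|_\Gamma=0.
\end{equation}
Let $H$ be the real space $H^1_0(\Omega)$, with $\scal{u,v}=\int_\Omega\nabla u\cdot\nabla v$ and norm $\norm{\cdot}$. Define $A=\Delta^{-1}\partial_2^2$ by $\scal{Au,v}=\int_\Omega\partial_2u\,\partial_2v$, so that \eqref{eq:sob} reads $u''+Au=0$. The operator $A$ is self-adjoint, its spectrum is $[0,1]$ \cite{Ra}, and $0$ and $1$ are not eigenvalues. We write the spectral parameter as $\cos^2\alpha$ and denote by $E$ the spectral measure of $A$ in the variable $\alpha\in(0,\pi/2)$.

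The problem, which comes from Sobolev's work \cite{So}, is to find the spectral type of $A$, and thus to decide whether the solutions of \eqref{eq:sob} are almost periodic, decay, or do neither. The relevant dynamical system goes back to John \cite{Jo}.

\begin{definition}
Put $e_\pm=(\cos\alpha,\pm\sin\alpha)$. Let $\Phi_\pm$ be the involution of $\Gamma$ that exchanges the endpoints of each chord parallel to $e_\pm$, and let $\Phi=\Phi_\alpha=\Phi_+\circ\Phi_-$. The \emph{trajectory of angle $\alpha$} from $x\in\Gamma$ is the polygonal line $x,\Phi_-x,\Phi x,\Phi_-\Phi x,\dots$. The rotation number of $\Phi_\alpha$ is denoted by $\rho(\alpha)$.
\end{definition}

Aleksandryan \cite{Al} showed that the spectrum is pure point in a disc, and that arbitrarily small deformations of the disc create continuous spectrum. Fokin \cite{Fo} found domains with singular continuous spectrum. More recent work was prompted by the observation of wave attractors \cite{MBSL} and by their analysis in \cite{CS}. Dyatlov, Wang and Zworski \cite{DWZ} proved a limiting absorption principle, and hence absolute continuity, near each angle at which $\Phi_\alpha$ has periodic points and all of them are hyperbolic. Colin de Verdi\`ere and Li \cite{CL} proved that, if $\rho(\alpha)$ is Diophantine, the spectral measure of a smooth vector gives mass $O(h^\infty)$ to $(\alpha-h,\alpha+h)$. These two theorems leave out the Liouville rotation numbers and the degenerate periodic orbits. To our knowledge, the spectral type has remained open even for analytic $\Gamma$, and even for generic $\Gamma$.

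Our starting point is the approach of Jaming and Kellay \cite{JK} to Heisenberg uniqueness pairs. They observe that a measure on $\Gamma$ whose Fourier transform vanishes on two lines is odd under two involutions of the above kind. They then show that it vanishes by means of wandering intervals or of an irrational rotation number. We apply this scheme to the generalized eigenfunctions of $A$. These are only distributions, and they can live on wandering intervals. The main step is to prove that those which represent the \emph{singular} spectrum cannot.

For $r\in\Q\cap(0,1)$ and $x\in\Gamma$, there is exactly one angle $\Lambda_r(x)$ at which the trajectory from $x$ closes with rotation number $r$. The function $\Lambda_r$ is smooth. Its range $I_r=\rho^{-1}(r)$ is a closed interval, possibly a point. Some arc $\Gamma_r\subset\Gamma$ contains exactly one vertex of each of these closed trajectories (see Sections \ref{sec:not} and \ref{sec:closed}). Put
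$$
\ii=\bigcup_rI_r,\qquad C_r=\{x\in\Gamma_r:\Lambda_r'(x)=0\}.
$$

\begin{main}
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item The absolutely continuous part of $A$ is unitarily equivalent to multiplication by $\cos^2\alpha$ on $L^2(\ii,\mathrm{d}\alpha;\ell^2)$.
\item The singular part of $A$ is unitarily equivalent to the direct sum over $r$ of the multiplications by $\cos^2\Lambda_r$ on $L^2(C_r)$, taken with respect to arc length.
\item For a Borel set $B$, one has $E(B)=0$ if and only if the vertices of the closed trajectories with angle in $B$ form a set of length zero.
\end{enumerate}
\end{main}

This has the following consequences for the solutions $u(t)=\cos(t\sqrt A)u_0$, $u_0\in H$, of \eqref{eq:sob}.

\begin{corollary}\label{cor:an}
If $\Gamma$ is real analytic, then $A$ has no singular continuous spectrum. Its eigenvalues correspond to the angles at which all trajectories are closed, and they have infinite multiplicity. Each $u(t)$ is the sum of an almost periodic solution and of a solution that tends to $0$ in $L^2(\Omega)$.
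\end{corollary}

\begin{corollary}\label{cor:gen}
For a dense $G_\delta$ set of domains in the $C^\infty$ topology, the spectrum of $A$ is purely absolutely continuous, and each $u(t)$ tends to $0$ in $L^2(\Omega)$.
\end{corollary}

\begin{corollary}\label{cor:ap}
All the solutions $u(t)$ are almost periodic if and only if every $\Lambda_r$ is constant.
\end{corollary}

Some ingredients are older. Closed trajectories give the piecewise constant generalized eigenfunctions of \cite{Al}, and superpositions of these were used by Zelenyak \cite{Ze} and Fokin \cite{Fo} to produce continuous spectrum. Proposition \ref{prop:Hr} below is a version of that construction. What is new is that it accounts for \emph{all} of the singular spectrum. A reduction to distributions on $\Gamma$ is also used in \cite{DWZ}, and the infinite multiplicity in (i) has a counterpart on closed surfaces \cite{Wa}. For irrational rotation numbers we rely on a theorem of Avila and Kocsard \cite{AK}. Domains with corners, nonconvex domains and three-dimensional containers are not treated.

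Section \ref{sec:tech} contains the technical lemmas, including the link with the Fourier transform. Section \ref{sec:wand} draws two spectral conclusions from wandering sets. Section \ref{sec:rot} treats irrational and then rational rotation numbers, and completes the proofs.

\section{Technical lemmas}\label{sec:tech}

\subsection{Notation}\label{sec:not}
Let $x:\R/\Z\to\Gamma$ be a regular counterclockwise parametrization. We identify $s$ with $x(s)$. The vector $(x(t)-x(s))/\sin\pi(t-s)$ is smooth and nonzero on $\R^2$. Its argument $\vartheta(s,t)$ is symmetric and satisfies
$$
\vartheta(s,t+1)=\vartheta(s,t)+\pi,\qquad
\partial_t\vartheta(s,t)=\frac{\det(x(t)-x(s),x'(t))}{|x(t)-x(s)|^2}>0.
$$
On the diagonal, the last inequality is the positivity of the curvature.

The equations $\vartheta(s,\Phi_\pm(s))=\pm\alpha$ define lifts of $\Phi_\pm$ that are decreasing in $s$ and smooth in $(s,\alpha)$. For the resulting lift of $\Phi_\alpha$ we have $\partial_\alpha\Phi_\alpha>0$, $\Phi_0(s)=s$ and $\Phi_{\pi/2}(s)=s+1$. Hence $0<\rho(\alpha)<1$ for $0<\alpha<\pi/2$. If $r=p/q$ in lowest terms, the function
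\begin{equation}\label{eq:delta}
\delta(s,\alpha)=\Phi_\alpha^q(s)-s-p
\end{equation}
satisfies $\partial_\alpha\delta>0$ and vanishes exactly on the graph of a smooth periodic function $\alpha=\Lambda_r(s)$. This function is analytic if $x$ is.

We write $\partial_\pm=e_\pm\cdot\nabla$, $B_h=(\alpha-h,\alpha+h)$ and $\dd=C^\infty(\overline\Omega)\cap H$. By elliptic regularity, $A\dd\subset\dd$. Constants may depend on $\Omega$ and $\alpha$.

\subsection{Families of chords}
Let $\sigma$ be a smooth orientation-reversing involution of $\Gamma$. We call the segments $[\sigma x,x]$ the $\sigma$-chords.

\begin{lemma}\label{lem:chords}
There is a diffeomorphism $Y$ of the closed unit disc onto $\overline\Omega$ that maps the vertical chords affinely onto the $\sigma$-chords. For $\varphi\in C^\infty(\Gamma)$, let $L_\sigma\varphi$ be the extension of $\varphi$ that is affine on each $\sigma$-chord. Then $L_\sigma\varphi\in C^\infty(\overline\Omega)$ and
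$$
\norm{L_\sigma\varphi}_{H^1(\Omega)}\le C\norm{\varphi}_{H^1(\Gamma)},\qquad
\norm{\partial_\sigma L_\sigma\varphi}_{L^2(\Omega)}\le C\norm{\varphi}_{L^2(\Gamma)},
$$
where $\partial_\sigma$ is the unit derivative along the chords.
\end{lemma}

\begin{proof}
Averaging arc length under $\sigma$ gives a parameter $\theta\in\R/2\pi\Z$ in which $\sigma\theta=-\theta$. A smooth even function of $\theta$ is a smooth function of $\cos\theta$ \cite{Wh}. Thus $x(\theta)=M(\cos\theta)+\sin\theta\,N(\cos\theta)$ with $M,N$ smooth, and $N$ does not vanish. Put $Y(y)=M(y_1)+y_2N(y_1)$.

On the circle, $\det(N,x')=\sin\theta\det DY$ and $x(\theta)-x(-\theta)=2\sin\theta\,N$. Therefore $\det DY=2|N|^2(\partial_t\vartheta)(-\theta,\theta)>0$ there, with $\vartheta$ written in the new parameter. Since $\det DY$ is affine in $y_2$, it is positive on the closed disc. Moreover, $Y$ maps the open disc into $\Omega$ and the circle bijectively onto $\Gamma$. It is thus a covering of degree one, that is, a diffeomorphism.

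Write $\varphi=\varphi_0(\cos\theta)+\sin\theta\,\varphi_1(\cos\theta)$, and let $\varphi_e$, $\varphi_o$ be these two terms. Then $(L_\sigma\varphi)\circ Y=\varphi_0(y_1)+y_2\varphi_1(y_1)$ is smooth. The integrals of $\varphi_1^2$, $\varphi_0'^2$ and $y_2^2\varphi_1'^2$ over the disc are constant multiples of
$$
\int\varphi_o^2\d\theta,\qquad\int\varphi_e'^2\d\theta,\qquad\int(\varphi_o'-\varphi_o\cot\theta)^2\d\theta.
$$
Since $\varphi_o(0)=\varphi_o(\pi)=0$, Hardy's inequality bounds the last one by $C\int\varphi_o'^2$. Both estimates follow.
\end{proof}

\subsection{The key lemma}
Fix $\alpha$. For $w\in C^\infty(\overline\Omega)$, define $Tw\in\dd$ by $\Delta Tw=\partial_+\partial_-w$. Since $\partial_+\partial_-=\cos^2\alpha\,\Delta-\partial_2^2$, we have
\begin{gather}
\scal{Tw,v}=\int_\Omega\partial_+w\,\partial_-v=\int_\Omega\partial_-w\,\partial_+v\qquad(v\in H),\label{eq:T}\\
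Tw=(\cos^2\alpha-A)w\qquad(w\in\dd).\label{eq:TA}
\end{gather}
The map $T$ is onto $\dd$. Indeed, given $g\in\dd$, extend $\Delta g$ to a function $F\in C_c^\infty(\R^2)$. Then
\begin{equation}\label{eq:w}
w_\alpha(x)=\int_0^\infty\!\!\int_0^\infty F(x-ae_+-be_-)\d a\d b
\end{equation}
is smooth in $(x,\alpha)$ and satisfies $Tw_\alpha=g$.

Put $L_\pm=L_{\Phi_\pm}$ and $S_\pm=TL_\pm$. If $\varphi\circ\Phi_\pm=\varphi$, then $\partial_\pm L_\pm\varphi=0$, and so $S_\pm\varphi=0$. Together with Lemma \ref{lem:chords}, \eqref{eq:T} and \eqref{eq:TA}, this gives, for all $\varphi\in C^\infty(\Gamma)$,
\begin{gather}
S_\pm(\varphi\circ\Phi_\pm)=-S_\pm\varphi,\qquad\norm{S_\pm\varphi}\le C\norm{\varphi}_{L^2},\label{eq:S1}\\
S_+\varphi-S_-\varphi=(\cos^2\alpha-A)(L_+\varphi-L_-\varphi),\qquad\norm{L_+\varphi-L_-\varphi}\le C\norm{\varphi}_{H^1}.\label{eq:S2}
\end{gather}

A \emph{generalized eigenfunction of angle $\alpha$} is a linear form $\Psi$ on $\dd$, continuous for the $C^\infty$ topology, that vanishes on $(A-\cos^2\alpha)\dd$.

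\begin{lemma}\label{lem:key}
Let $\Psi$ be a generalized eigenfunction of angle $\alpha$. The formula $\omega(w|_\Gamma)=\Psi(Tw)$ defines a distribution $\omega$ on $\Gamma$, and
$$
\omega(\varphi\circ\Phi_\pm)=-\omega(\varphi),\qquad\omega(\varphi\circ\Phi)=\omega(\varphi),\qquad\omega(1)=0.
$$
If $\omega=0$, then $\Psi=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:TA}, $\Psi(Tw)$ depends only on $w|_\Gamma$. A continuous extension operator shows that $\omega$ is a distribution. We have $\omega=\Psi\circ S_+=\Psi\circ S_-$, so the identities follow from \eqref{eq:S1}. The last claim holds because $T$ is onto.
\end{proof}

Testing on plane waves that are constant along $e_+$ or along $e_-$ shows that $\widehat\omega$ vanishes on the two lines $e_\pm^\perp$. We are thus in the situation of \cite{JK}, with a distribution in place of a measure.

\subsection{Eigenfunction expansions}
The next lemma is standard \cite{Be}. We include the proof because we need the precise form of the limit. Let $\kk=H^3(\Omega)\cap H$, with the $H^3$ norm. Its embedding into $H$ is Hilbert--Schmidt. Fix an orthonormal basis $(g_k)$ of $\kk$, so that $\sum\norm{g_k}^2<\infty$.

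\begin{lemma}\label{lem:exp}
Let $v\in H$ and $\mu=\scal{E(\cdot)v,v}$. For $\mu$-almost every $\alpha$, the limit
$$
\Psi_\alpha(g)=\lim_{h\to0}\frac{\scal{E(B_h)v,g}}{\mu(B_h)}
$$
exists for all $g\in\dd$ and defines a generalized eigenfunction of angle $\alpha$. Moreover, $\scal{v,g}=\int\Psi_\alpha(g)\d\mu(\alpha)$.
\end{lemma}

\begin{proof}
The spectral theorem gives $\scal{E(\cdot)v,g_k}=a_k\mu$ with $\int a_k^2\d\mu\le\norm{g_k}^2$. Hence $\Psi_\beta(g_k)=a_k(\beta)$ defines an element of $L^2(\mu;\kk')$, and $\scal{E(B)v,g}=\int_B\Psi_\beta(g)\d\mu(\beta)$. By the Lebesgue--Besicovitch theorem, for $\mu$-almost every $\alpha$ the $\mu$-mean of $\norm{\Psi_\beta-\Psi_\alpha}_{\kk'}$ over $B_h$ tends to $0$. This gives the limit. Finally, $\Psi_\alpha((A-\cos^2\alpha)g)$ is the limit of the means of $(\cos^2\beta-\cos^2\alpha)\Psi_\beta(g)$, which is $0$.
\end{proof}

We denote by $\omega_\alpha$ the distribution that Lemma \ref{lem:key} attaches to $\Psi_\alpha$.

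\section{Spectral information obtained from wandering sets}\label{sec:wand}

An open interval $J\subset\Gamma$ is \emph{wandering} if the intervals $J_n=\Phi^n(J)$, $n\in\Z$, are pairwise disjoint. When $\rho(\alpha)$ is rational, every non-periodic point lies in such an interval.

If $J$ is wandering, the oscillation of $\log(\Phi^n)'$ on $J$ is at most $C\sum_k|J_k|\le C$. So, for fixed $\chi\in C_c^\infty(J)$, the functions $\chi_n=\chi\circ\Phi^{-n}$ have disjoint supports and satisfy
\begin{equation}\label{eq:dist}
\norm{\chi_n}_{L^2}^2\le C|J_n|,\qquad\norm{\chi_n}_{H^1}^2\le C|J_n|^{-1}.
\end{equation}

\subsection{The singular spectrum}
In \cite{JK}, an invariant measure vanishes on a wandering interval because its total mass is finite. The following is our substitute for that argument.

\begin{proposition}\label{prop:wand}
In Lemma \ref{lem:exp}, assume that $\mu$ is singular. Then, for $\mu$-almost every $\alpha$, the distribution $\omega_\alpha$ vanishes on every wandering interval of $\Phi_\alpha$.
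\end{proposition}

\begin{proof}
Since $\mu$ is singular, $\mu(B_h)/h\to\infty$ as $h\to0$ for $\mu$-almost every $\alpha$. Fix such an $\alpha$ at which Lemma \ref{lem:exp} also holds, and put $z=E(B_h)v$. Then $\norm{z}^2=\mu(B_h)$ and $\norm{(A-\cos^2\alpha)z}\le h\norm{z}$. By \eqref{eq:S1},
$$
S_+(\psi\circ\Phi-\psi)=(S_+-S_-)(\psi\circ\Phi+\psi\circ\Phi_+).
$$
Hence \eqref{eq:S1} and \eqref{eq:S2} give, for all smooth $\psi$ and $\eta$,
\begin{equation}\label{eq:almost}
|\scal{z,S_+(\psi\circ\Phi-\psi+\eta)}|\le C\norm{z}\bigl(h\norm{\psi}_{H^1}+\norm{\eta}_{L^2}\bigr).
\end{equation}

Let $J$ be wandering and $\chi\in C_c^\infty(J)$. For $N\ge1$, put
$$
K=\sum_{n=0}^N\frac1{|J_n|},\qquad c_n=\frac1{K|J_n|},\qquad
\eta=\sum_{n=0}^Nc_n\chi_n,\qquad\psi=\sum_{k=1}^N\Bigl(\sum_{n=k}^Nc_n\Bigr)\chi_k.
$$
Since $\sum c_n=1$ and $\chi_k\circ\Phi=\chi_{k-1}$, we have $\chi=\psi\circ\Phi-\psi+\eta$. By \eqref{eq:dist}, $\norm{\eta}_{L^2}^2\le C/K$ and $\norm{\psi}_{H^1}^2\le CK$. Take $h=1/K$, which tends to $0$ as $N\to\infty$. Then \eqref{eq:almost} yields
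$$
\frac{|\scal{E(B_h)v,S_+\chi}|}{\mu(B_h)}\le C\Bigl(\frac{h}{\mu(B_h)}\Bigr)^{1/2}\longrightarrow0.
$$
Thus $\omega_\alpha(\chi)=\Psi_\alpha(S_+\chi)=0$.
\end{proof}

\subsection{The absolutely continuous spectrum}
When the periodic points are hyperbolic, the order $h^{1/2}$ obtained above is attained.

\begin{proposition}\label{prop:mult}
The absolutely continuous part of $A$ has infinite multiplicity at almost every $\alpha\in\ii$.
\end{proposition}

\begin{proof}
Write $\mu_g=\scal{E(\cdot)g,g}$. Apply Fatou's theorem on Poisson integrals to the measures $\scal{E(\cdot)g_j,g_k}$ and to the finite measure $\sum\mu_{g_k}$. It shows that, for almost every $\alpha$, the limit
$$
D_\alpha(g)=\lim_{h\to0}\frac h\pi\int\frac{\mathrm{d}\mu_g(\beta)}{(\beta-\alpha)^2+h^2}
$$
exists for all $g\in\kk$ and is a bounded quadratic form on $\kk$. Its matrix is the Gram matrix of the vectors $g_k(\alpha)$ in the direct integral representation of the absolutely continuous part. It therefore suffices to show that $D_\alpha$ has infinite rank.

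By Sard's theorem, we may assume that $\alpha\in I_r$ is a regular value of $\Lambda_r$. Then the zeros of $\delta(\cdot,\alpha)$ are simple, so the periodic points are hyperbolic and finite in number. Choose a non-periodic point that is fixed by none of the reflections $\Phi_-\Phi^n$. A small interval $J$ around it is wandering, has no periodic point in its closure, and is disjoint from all the $\Phi_-(J_n)$. Indeed, $J_n$ and $\Phi_-(J_n)$ approach the periodic set as $|n|\to\infty$, so only finitely many $n$ matter. The lengths $|J_n|$ are comparable to decreasing geometric sequences as $n\to\pm\infty$. For small $h$, we can thus choose integers $a<0<b$ with $|J_a|\asymp|J_b|\asymp h$, and then $\sum_{n=a}^b|J_n|^{-1}\le C/h$.

Let $0\neq\chi\in C_c^\infty(J)$, and put
$$
\Xi=\sum_{n=a}^b\chi'\circ\Phi^{-n},\qquad G=\Xi+\Xi\circ\Phi_-,\qquad z=L_+G-L_-G\in\dd.
$$
Then $G\circ\Phi_-=G$ and $G-G\circ\Phi_+=\zeta-\zeta\circ\Phi_+$, where
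$$
\zeta=\Xi-\Xi\circ\Phi^{-1}=\chi'\circ\Phi^{-a}-\chi'\circ\Phi^{-b-1}.
$$
By \eqref{eq:S1} and \eqref{eq:S2}, $(\cos^2\alpha-A)z=S_+G=S_+\zeta$. Hence \eqref{eq:dist} gives
\begin{equation}\label{eq:quasi}
\norm{z}^2\le C/h,\qquad\norm{(A-\cos^2\alpha)z}^2\le Ch.
\end{equation}

For small $h$ we have $G=G\circ\Phi_+=\chi'$ on $J$. On the $\Phi_+$-chords that end in $J$, the function $L_+G$ therefore depends only on $\ell=x_2\cos\alpha-x_1\sin\alpha$. Note that $\partial_-\ell=-\sin2\alpha$ and $\partial_-L_-G=0$. Integrating first along these chords in \eqref{eq:T}, we find
$$
\scal{z,S_+\chi}=\int_\Omega\partial_+L_+\chi\;\partial_-L_+G=-\sin2\alpha\int_\Gamma\chi\d G=\sin2\alpha\int\chi'^2\d s.
$$
This is a nonzero constant independent of $h$. On the other hand, $|\beta-\alpha|\le C|\cos^2\beta-\cos^2\alpha|$. So the Cauchy--Schwarz inequality and \eqref{eq:quasi} give, for $g=S_+\chi$,
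$$
\scal{z,g}^2\le\int\bigl((\beta-\alpha)^2+h^2\bigr)\d\mu_z\int\frac{\mathrm{d}\mu_g}{(\beta-\alpha)^2+h^2}
\le Ch\int\frac{\mathrm{d}\mu_g}{(\beta-\alpha)^2+h^2}.
$$
Thus $D_\alpha(S_+\chi)>0$ for every nonzero $\chi\in C_c^\infty(J)$, and $D_\alpha$ has infinite rank.
\end{proof}

\section{The spectrum and rotation numbers}\label{sec:rot}

\subsection{Irrational rotation numbers}
The angles outside $\ii$ form a set of positive Lebesgue measure \cite{He}, and at these angles $\Phi_\alpha$ need not be smoothly conjugate to a rotation. The following theorem requires no arithmetic condition.

\begin{theorem}[Avila and Kocsard \cite{AK}]\label{th:AK}
Let $\Phi$ be an orientation-preserving $C^\infty$ diffeomorphism of the circle with irrational rotation number. Every distribution $\omega$ such that $\omega(\varphi\circ\Phi)=\omega(\varphi)$ for all smooth $\varphi$ is a multiple of the invariant probability measure.
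\end{theorem}

\begin{corollary}\label{cor:irr}
$E\bigl((0,\pi/2)\setminus\ii\bigr)=0$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:exp} to a vector $v$ in the range of this projection. For $\mu$-almost every $\alpha$, the number $\rho(\alpha)$ is irrational, $\omega_\alpha$ is invariant and $\omega_\alpha(1)=0$. By Theorem \ref{th:AK}, $\omega_\alpha=0$. Hence $\Psi_\alpha=0$ and $v=0$.
\end{proof}

\subsection{The subspace generated by closed trajectories}\label{sec:closed}
Fix $r=p/q$ and write $\Lambda=\Lambda_r$. Let $\sigma_\pm(s)$ be the value of $\Phi_\pm(s)$ at the angle $\Lambda(s)$. Since $\Phi_\pm$ conjugates $\Phi$ to $\Phi^{-1}$, it preserves periodic points, so $\Lambda\circ\sigma_\pm=\Lambda$. It follows that $\sigma_\pm$ are smooth involutions. They reverse orientation because their lifts satisfy $\sigma_\pm(s+1)=\sigma_\pm(s)-1$. Moreover, $(\sigma_+\sigma_-)^q(s)=s+p$.

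Thus $\sigma_\pm$ generate a finite group of diffeomorphisms of $\Gamma$. Averaging arc length over it gives a parameter $t\in\R/\Z$ in which
$$
\sigma_-(t)=-t,\qquad\sigma_+(t)=r-t.
$$
We take $\Gamma_r=\{0\le t\le1/(2q)\}$. Call a function of $t$ \emph{invariant} if it is smooth, even and $1/q$-periodic. The derivatives of the invariant functions are exactly the smooth, odd, $1/q$-periodic functions.

For invariant $f$, put $f^\pm=L_{\sigma_\pm}f$, which is constant on each $\sigma_\pm$-chord. By Lemma \ref{lem:chords}, $u_f=f^+-f^-$ belongs to $\dd$. Let $H_r$ be the closure in $H$ of the set of these functions. For $g\in C^\infty(\overline\Omega)$, let $*\mathrm{d}g=\partial_1g\d x_2-\partial_2g\d x_1$, and let $F_g(t)$ be the integral of $*\mathrm{d}g$ along the closed trajectory of angle $\Lambda(t)$ from $t$.

\begin{proposition}\label{prop:Hr}
The subspace $H_r$ reduces $A$, and $A|_{H_r}$ is unitarily equivalent to multiplication by $\cos^2\Lambda$ on $L^2(\Gamma_r)$. Every $g\in\dd$ can be written as $g=u_f+g_0$, with $f$ invariant and $F_{g_0}=0$.
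\end{proposition}

\begin{proof}
Let $F_g^\pm(t)$ be the integral of $*\mathrm{d}g$ along the chord from $\sigma_\pm t$ to $t$. Then $F_g^\pm\circ\sigma_\pm=-F_g^\pm$ and
$$
F_g(t)=\sum_{k=0}^{q-1}(F_g^+-F_g^-)(t+k/q).
$$
So $F_g$ is smooth, odd and $1/q$-periodic. The $\sigma_\pm$-chords foliate $\Omega$, each of them occurs twice as $t$ runs over $\R/\Z$, and each moves to its left as $t$ increases. The coarea formula therefore gives
\begin{equation}\label{eq:coarea}
\int_\Omega\nabla f^\pm\cdot\nabla g=-\frac12\int_0^1f'F_g^\pm\d t.
\end{equation}
In particular, for $g\in\dd$,
\begin{equation}\label{eq:pair}
\scal{u_f,g}=-\frac1{2q}\int_0^1f'F_g\d t.
\end{equation}

On a chord with unit direction $e$ and unit normal $n$, we have $\partial_2=n_2\partial_n+e_2\partial_e$ and $n_2^2=\cos^2\Lambda$. If $g\in\dd$, the integral of $\partial_eg$ along the chord vanishes. Repeating the computation with $\partial_2f^\pm\,\partial_2g$ in place of $\nabla f^\pm\cdot\nabla g$, we get
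\begin{equation}\label{eq:inter}
Au_f=u_{\tilde f},\qquad\text{where }\tilde f'=(\cos^2\Lambda)f'.
\end{equation}

We now compute the inner product. Let $k$ be invariant, and fix a $\sigma_+$-chord with endpoint $t_0$. It meets the $\sigma_-$-chords at the angles $\Lambda(t_0)+\Lambda^-$, which lie in $(0,\pi)$. Along it, therefore,
$$
*\mathrm{d}k^-=-\cot(\Lambda(t_0)+\Lambda^-)\d k^-=-\mathrm{d}K^-,
$$
where $K$ is an invariant function with $K'=\cot(\Lambda(t_0)+\Lambda)k'$. As $K(t_0)=K(\sigma_+t_0)$, the integral along the chord is zero. By \eqref{eq:coarea}, $\int\nabla f^+\cdot\nabla k^-=0$, and likewise with $f$ and $k$ exchanged.

In the coordinates $y$ of Lemma \ref{lem:chords} for $\sigma_+$, the functions $f^+$ and $k^+$ depend only on $y_1=\cos\theta$. Let $j$ be the smooth positive function $(|\nabla y_1|^2\circ Y)\det DY$ on the closed disc. Then
$$
\int_\Omega\nabla f^+\cdot\nabla k^+=\int_0^\pi\partial_\theta f\,\partial_\theta k\Bigl(\int_{-1}^1j(\cos\theta,a\sin\theta)\d a\Bigr)\d\theta.
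$$
The same formula holds for $\sigma_-$. Since $f'k'$ is invariant, we may average the weights over the group, and we obtain
\begin{equation}\label{eq:norm}
\scal{u_f,u_k}=\int_0^1f'k'\,m\d t
\end{equation}
with $m$ invariant and positive.

The derivatives $f'$ are dense in $L^2(\Gamma_r)$, so \eqref{eq:inter} and \eqref{eq:norm} prove the first assertion. For the second, choose $f$ with $f'=-F_g/(2qm)$. By \eqref{eq:pair} and \eqref{eq:norm}, $g_0=g-u_f$ is orthogonal to $H_r$. Then \eqref{eq:pair} shows that $F_{g_0}=0$.
\end{proof}

\subsection{Rational rotation numbers}

\begin{proposition}\label{prop:rat}
Let $\alpha\in I_r$ and let $\Psi$ be a generalized eigenfunction of angle $\alpha$. Assume that the associated distribution $\omega$ is supported on the periodic points of $\Phi_\alpha$, and that $\Psi(u_f)=0$ for every invariant $f$. Then $\Psi=0$.
\end{proposition}

\begin{proof}
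Write $\delta=\delta(\cdot,\alpha)$, as in \eqref{eq:delta}. The periodic set is $Z=\{\delta=0\}$.

\smallskip\noindent\emph{First step: $\delta\omega=0$.}
This is clear if $Z=\Gamma$, so assume that $Z\ne\Gamma$. A distribution of order $N$ annihilates the functions that vanish on its support together with their first $N$ derivatives \cite[Theorem 2.3.3]{Ho}. Hence $\delta^{N+1}\omega=0$ for some $N$. It suffices to show that $\delta^{n+1}\omega=0$ implies $\delta^n\omega=0$ for $n\ge1$.

Let $\psi\in C^\infty(\Gamma)$. Correcting the mean value away from $Z$, we find $\chi\in C^\infty(\Gamma)$ with $\chi'=\delta^{n-1}\psi$ near $Z$. For $0\le a\le1$ we have $\delta(s+a\delta(s))=\delta(s)\kappa(s,a)$, where
$$
\kappa(s,a)=1+\int_0^a\delta'(s+c\,\delta(s))\d c.
$$
This function is positive because $\delta'>-1$. Near $Z$, it follows that
$$
\chi(\Phi^qs)-\chi(s)=\delta(s)^n\int_0^1\kappa(s,a)^{n-1}\psi(s+a\delta(s))\d a=\delta^nc_n\psi+\delta^{n+1}R,
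$$
where $c_n=\int_0^1\kappa^{n-1}\d a>0$ and $R$ are smooth. The distribution $\omega$ annihilates the left-hand side by invariance, and the last term by hypothesis. Thus $\omega(\delta^nc_n\psi)=0$ for all $\psi$, that is, $\delta^n\omega=0$.

\smallskip\noindent\emph{Second step.}
By Proposition \ref{prop:Hr}, it remains to show that $\Psi(g)=0$ when $g\in\dd$ and $F_g=0$. For $\beta\in(0,\pi/2)$, let $w=w_\beta$ be given by \eqref{eq:w}, and let $\varphi_\beta=w|_\Gamma$. With all maps taken at the angle $\beta$, put
$$
\Sigma(s,\beta)=\sum_{k=0}^{q-1}(\varphi_\beta-\varphi_\beta\circ\Phi_-)(\Phi^ks).
$$
This is a smooth function of $(s,\beta)$.

In the coordinates $x=\xi_+e_++\xi_-e_-$, consider the form $\tau=\partial_+w\d\xi_+-\partial_-w\d\xi_-$. Since $\partial_+\partial_-w=\Delta g$ in $\overline\Omega$, we have
$$
\mathrm{d}\tau=\frac2{\sin2\beta}\,\Delta g\d x_1\wedge\mathrm{d}x_2=\frac2{\sin2\beta}\,\mathrm{d}{*\mathrm{d}g}.
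$$
Moreover, $\tau=\pm\mathrm{d}w$ along the chords parallel to $e_\pm$. If $\beta=\Lambda_r(s)$, the trajectory from $s$ is closed, and the integral of $\tau$ along it equals $2\Sigma(s,\beta)$. As $\overline\Omega$ is convex, this integral also equals $2F_g(s)/\sin2\beta=0$.

So $\Sigma$ vanishes on the zero set of $\delta(s,\beta)$. Since $\partial_\beta\delta>0$, the quotient $\Sigma/\delta$ is smooth. The first step and Lemma \ref{lem:key} now give
$$
0=\omega(\Sigma(\cdot,\alpha))=2q\,\omega(\varphi_\alpha)=2q\,\Psi(g).\qedhere
$$
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of the Main Theorem]
The spectral measure of $A|_{H_r}$ is carried by $I_r$, and these intervals are disjoint. So the subspaces $H_r$ are mutually orthogonal. The orthogonal complement of their sum reduces $A$, and we claim that $A$ is absolutely continuous on it.

Let $v$ be a vector of this complement whose spectral measure $\mu$ is singular, and apply Lemma \ref{lem:exp}. By Corollary \ref{cor:irr}, $\mu$-almost every $\alpha$ belongs to some $I_r$. By Proposition \ref{prop:wand}, $\omega_\alpha$ is supported on the periodic points. Since $E(B_h)v\perp H_r$, the form $\Psi_\alpha$ vanishes on all the $u_f$. Proposition \ref{prop:rat} gives $\Psi_\alpha=0$, so $v=0$. This proves the claim.

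Multiplication by $\cos^2\Lambda_r$ is absolutely continuous on $L^2(\Gamma_r\setminus C_r)$, because $\Lambda_r$ is a local diffeomorphism there. It is singular on $L^2(C_r)$, because $\Lambda_r(C_r)$ is a null set. The claim and Proposition \ref{prop:Hr} thus give (ii). Assertion (i) follows from Corollary \ref{cor:irr} and Proposition \ref{prop:mult}.

The condition in (iii) says that every $\Lambda_r^{-1}(B)$ has length zero. By Proposition \ref{prop:Hr}, it holds exactly when $E(B)$ vanishes on every $H_r$. If it holds, then $B\cap I_r=\Lambda_r(\Lambda_r^{-1}(B))$ is a null set for each $r$, since $\Lambda_r$ is Lipschitz. By the claim and Corollary \ref{cor:irr}, $E(B)$ then vanishes on the complement as well.
\end{proof}

If $u_0$ lies in the absolutely continuous subspace, the Riemann--Lebesgue lemma shows that $u(t)\to0$ weakly in $H$, hence strongly in $L^2(\Omega)$. If $u_0$ lies in the closed span of the eigenvectors, then $u(t)$ is almost periodic.

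\begin{proof}[Proof of Corollaries \ref{cor:an} and \ref{cor:ap}]
If $\Gamma$ is analytic, each $\Lambda_r$ is constant or has finitely many critical points. In (ii), the first case contributes an eigenvalue of infinite multiplicity and the second contributes nothing. This proves Corollary \ref{cor:an}.

If every $\Lambda_r$ is constant, the spectrum is pure point. Otherwise $\ii$ has positive measure, and (i) provides a nonzero solution that tends to $0$. Such a solution is not almost periodic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
Identify domains with their support functions. These form an open subset of $C^\infty(\R/\Z)$, hence a Baire space. Parametrize $\Gamma$ by the direction of its normal. Then $\Lambda_r\in C^1$ depends continuously on the domain. So the set $U_{r,n}$ of domains for which $\{\Lambda_r'=0\}$ has measure less than $1/n$ is open. It contains every analytic domain with nonconstant $\Lambda_r$. Nonconstancy is an open condition and analytic domains are dense. Hence $U_{r,n}$ is dense as soon as the domains with nonconstant $\Lambda_r$ are dense.

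Suppose that $\Lambda_r\equiv\alpha$. Take two closed trajectories of angle $\alpha$ with no common vertex, the first having $2q$ distinct vertices. Push $\Gamma$ slightly outwards on a short arc around one vertex of the first trajectory, away from all the other vertices of both. The second trajectory stays closed. Start the first at one of its unchanged vertices. It leaves the modified arc along a different parallel line, and from then on it follows the original dynamics, which is injective. So it no longer closes after $2q$ sides, and the new $\Lambda_r$ is not constant.

On the dense $G_\delta$ set $\bigcap_{r,n}U_{r,n}$, all the sets $C_r$ have length zero, and (ii) concludes the proof.
\end{proof}

The functions $\Lambda_r$ are all constant for an ellipse. We leave open whether this property characterizes ellipses among the domains considered here.

\end{document}
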